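\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\Zd}{{\mathbb Z^d}}
\newcommand{\mH}{{\mathbb H}}
\newcommand{\mP}{{\mathbb P}}
\newcommand{\mE}{{\mathbb E}}
\newcommand{\pc}{p_{\rm c}}
\newcommand{\sB}{{\sf B}}
\newcommand{\sH}{{\sf H}}
\newcommand{\sP}{{\sf P}}
\newcommand{\sX}{{\sf X}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cQ}{{\mathcal Q}}
\newcommand{\cT}{{\mathcal T}}
\newcommand{\vep}{\varepsilon}

\title{The bubble condition fails for self-avoiding walk\\
in three and four dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study strictly self-avoiding walk in $\Zd$ with a symmetric step
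distribution of finite range, the nearest-neighbor model included. The
standard criterion for mean-field behavior is the bubble condition, which says
that the critical two-point function is square summable. Hara and Slade proved
it for $d\ge5$, and it has long been expected to fail for $d\le4$. We prove
that it fails for $d=3$ and $d=4$. We also prove that, for $2\le d\le4$, the
last meeting time of two independent self-avoiding walks is not tight as the
critical point is approached. The main step is to show that the bubble
condition alone forces the walk to be diffusive, so that $\nu=1/2$. The proof
compares two ways of cutting a walk into half-space walks. It uses no expansion
and no small parameter.
\end{abstract}

\section{Introduction and main results}\label{s:results}
Self-avoiding walk is the basic lattice model of a linear polymer. Its critical
behavior is predicted to change in dimension four. Above four dimensions, two
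long walks from the same point should eventually stop meeting, and the
self-avoidance constraint should only affect constants. In four or fewer
dimensions they should keep meeting on all scales. The lace expansion has
confirmed the first half of this picture, and gives very detailed information
there. For example, van der Hofstad and Sakai \cite{hsa05} computed the critical
point of the spread-out model beyond its mean-field value. All results of this
kind assume that $d>4$, and rest on the finiteness of the \emph{bubble diagram}.

This paper concerns the second half of the picture. We show that the
restriction $d>4$ belongs to the model and not to the method: in four or fewer
dimensions the critical bubble diagram is infinite, whatever the range of the
steps. Thus four is the upper critical dimension of self-avoiding walk in the
sense of the bubble condition.

\subsection{Model}\label{ss:model}
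Let $d\ge2$, and let $o$ be the origin of $\Zd$. We fix a probability
distribution $D$ on $\Zd\setminus\{o\}$ that is invariant under permutations and
sign changes of the coordinates. We assume that $D(e_1)>0$, and that $D(x)=0$ if
$\|x\|_\infty>L$, for some $L<\infty$. The two main examples are the
nearest-neighbor model and the uniform spread-out model,
\begin{equation}\label{e:examples}
D(x)=\frac{{\bf 1}\{|x|=1\}}{2d},\qquad\qquad
D(x)=\frac{{\bf 1}\{0<\|x\|_\infty\le L\}}{(2L+1)^d-1}.
\end{equation}

A \emph{walk} is a sequence $\omega=(\omega(0),\dots,\omega(n))$ of distinct
sites. It starts at $o$ unless we say otherwise. We write $|\omega|=n$, and
$\omega[s,t]$ for the part between times $s$ and $t$. The first coordinate $x_1$
of a site is its \emph{height}, and $\omega_1(i)$ is the height of $\omega(i)$.
Let
\begin{equation}
W_p(\omega)=\prod_{i=1}^{|\omega|}p\,D\big(\omega(i)-\omega(i-1)\big),\qquad
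\tau_p(x)=\sum_{\omega:o\to x}W_p(\omega),\qquad
\chi_p=\sum_{x}\tau_p(x).
\end{equation}
The critical point $\pc$ is the radius of convergence of $\chi_p$. The bubble
diagram is
\begin{equation}
\sB=\sum_{x\in\Zd}\tau_{\pc}(x)^2\in[1,\infty],
\end{equation}
and the \emph{bubble condition} is the statement that $\sB<\infty$.

For $p<\pc$, let $\mP_p(\omega)=W_p(\omega)/\chi_p$. Let $\mP_n$ be the
probability measure on $n$-step walks that is proportional to $W_1$, with
expectation $\mE_n$. The mass $m_p$, or inverse correlation length, and the
susceptibility of the half-space $\mH=\{x:x_1\ge0\}$ are
\begin{equation}
m_p=\sup\Big\{\theta:\sum_x\tau_p(x)e^{\theta x_1}<\infty\Big\},\qquad\qquad
\chi_p^+=\sum_{\omega\subset\mH}W_p(\omega).
\end{equation}
Finally, the \emph{last meeting time} of two walks from $o$ is
\begin{equation}
\cT=\cT(\omega,\omega')=\max\{i+j:\omega(i)=\omega'(j)\}.
\end{equation}

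Constants $c,C\in(0,\infty)$ may change from line to line, and depend only on
$D$ unless indicated. We write $f\asymp g$ if $cg\le f\le Cg$.

\subsection{Main results}
\begin{thm}\label{thm:main}
Let $2\le d\le4$. Then $\sB=\infty$. Moreover,
\begin{equation}\label{e:meet}
\lim_{r\to\infty}\,\limsup_{p\uparrow\pc}\,(\mP_p\times\mP_p)(\cT>r)>0.
\end{equation}
\end{thm}

The first statement is about a sum of unnormalized weights. The second one says
that late intersections do occur, with a probability that does not vanish. It is
an analogue of the theorem that two simple random walks meet infinitely often
when $d\le4$ \cite{et60,l91}.

Theorem~\ref{thm:main} is a consequence of the next two theorems, which are
valid for every $d\ge2$.

\begin{thm}\label{thm:diffusive}
Suppose that $\sB<\infty$. Then, for $n\ge1$, $r\ge0$ and $\frac23\pc\le p<\pc$,
\begin{gather}
\mE_n|\omega(n)|^2\asymp n,\qquad\qquad
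\mP_n(|\omega(n)|\ge r)\le Ce^{-cr^2/n},\label{e:msd}\\
m_p\asymp(\pc-p)^{1/2},\qquad\qquad\chi_p^+\asymp(\pc-p)^{-1/2}.\label{e:mass}
\end{gather}
\end{thm}

\begin{thm}\label{thm:tight}
The bubble condition holds if and only if
\begin{equation}\label{e:tight}
\rho(r)\equiv\sup_{p<\pc}\,(\mP_p\times\mP_p)(\cT>r)\longrightarrow0
\qquad\text{as }r\to\infty.
\end{equation}
\end{thm}

For $d\ge5$, it is known that $\sB<\infty$ for the nearest-neighbor model
\cite{hs92a,hs92b}, and for the uniform spread-out model with $L$ sufficiently
large \cite[Section~6.2]{ms93}. We therefore obtain a complete answer for these
models.

\begin{cor}
For the nearest-neighbor model, and for the uniform spread-out model with $L$
sufficiently large, the bubble condition, the tightness \eqref{e:tight} and the
inequality $d\ge5$ are equivalent.
\end{cor}

Theorem~\ref{thm:main} also bounds the exponent $\eta$ in the predicted decay
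$\tau_{\pc}(x)\approx|x|^{-(d-2+\eta)}$. If this exponent exists, then
$\eta\le\frac12$ for $d=3$ and $\eta\le0$ for $d=4$. The latter is the predicted
value. More precisely, for $d=4$ and $s>\frac12$, no bound
$\tau_{\pc}(x)\le C|x|^{-2}[\log(1+|x|)]^{-s}$ can hold for all $x\ne o$.

Let us compare these results with earlier work. It is classical that the bubble
condition implies $\chi_p\asymp(\pc-p)^{-1}$; see \cite{bff84} and
\cite[Section~1.5]{ms93}. Diffusive behavior has been obtained from the lace
expansion \cite{bs85,hs92a,ms93}, and recently from a random walk comparison
\cite{dmps26}. Both methods need a small parameter, whereas
Theorem~\ref{thm:diffusive} allows $\sB$ to be any finite number. Without any
assumption, the walk is known to be sub-ballistic \cite{dh13}.

For $d=2$, the divergence of $\sB$ is an easy consequence of the Simon--Lieb
inequality, which shows that $\tau_{\pc}$ has a sum at least $c$ over each shell
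of width $L$. That argument fails for $d\ge3$. For $d=4$, Bauerschmidt, Brydges
and Slade \cite{bbs15a,bbs15b} found the logarithmic correction to the
susceptibility and the $|x|^{-2}$ decay of the two-point function for the
\emph{weakly} self-avoiding walk at small coupling. This decay makes the
bubble of that model infinite. Their renormalization group analysis does not
reach the nearest-neighbor strictly self-avoiding walk, or $d=3$. The closest
analogue of Theorem~\ref{thm:main} is due to Duminil-Copin and Panis
\cite{dp25}, who proved that the bubble diagram of the nearest-neighbor Ising
model diverges for $d=3,4$. Their proof uses reflection positivity and random
currents, and neither is available for self-avoiding walk.

Some natural questions remain open. We obtain no rate for the divergence of the
bubble. We expect the limit in \eqref{e:meet} to be 1, and $(\pc-p)\chi_p$ to be
unbounded for $d\le4$, but we prove neither statement.

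\subsection{Overview of the proof}\label{ss:overview}
Suppose that $\sB<\infty$, and let $\xi_p$ be the expected maximal height under
$\mP_p$. There are two ways of producing half-space walks from an unconstrained
walk. Cutting at a lowest site produces two of them. Cutting at a time when the
height sets a new record produces one, and the number of records is comparable
to the maximal height. This gives
\begin{equation}\label{e:two}
\chi_p\le(\chi_p^+)^2,\qquad\qquad\xi_p\le L\chi_p^+.
\end{equation}
The first of these decompositions was used by Hammersley and Welsh \cite{hw62}.
For random walk, such counts belong to fluctuation theory \cite{sa54,p96}.

We prove that both inequalities in \eqref{e:two} can be reversed up to
constants. Then $\xi_p^2\asymp\chi_p\asymp(\pc-p)^{-1}$, which is diffusive
behavior. It follows that walks of length about $n$ have total critical weight
of order $n$ and end in a ball of volume of order $n^{d/2}$. By the
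Cauchy--Schwarz inequality they contribute at least $cn^{2-d/2}$ to $\sB$. The
sum of these contributions over dyadic $n$ is finite only if $d>4$.

To reverse the first inequality in \eqref{e:two}, we show that two half-space
walks, started far enough apart on the boundary of $\mH$, are disjoint with
probability at least $\frac12$. The tail of the bubble diagram would give this
for unconstrained walks. The difficulty is that staying in $\mH$ is a rare
event. We need to compare the conditioned walk with the unconditioned one on
every scale, without losing a constant from one scale to the next, and without
knowing the exponents in advance.

The rest of the paper is organized as follows. In Section~\ref{s:scale} we
define a length scale $\ell(t)$ for walks of length $t$, and show that it is
regular. In Section~\ref{s:half} we study half-space walks and prove
Theorem~\ref{thm:diffusive} and the divergence of $\sB$. In Section~\ref{s:meet}
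we prove Theorem~\ref{thm:tight}, and with it \eqref{e:meet}.
Appendix~\ref{s:taub} contains a lemma on submultiplicative sequences.

\section{The length scale under the bubble condition}\label{s:scale}
We first fix notation for the rest of the paper. Let $W=W_{\pc}$. The
\emph{weight} of a set of walks is the sum of $W$ over that set. By
\emph{cutting} we mean splitting a walk at given times and forgetting that the
pieces avoid each other, which gives upper bounds on weights. Let
\begin{equation}
G_n(x)=\sum_{\omega:o\to x,\ |\omega|=n}W(\omega),\qquad
Z_n(\theta)=\sum_xG_n(x)e^{\theta x_1},\qquad a_n=Z_n(0).
\end{equation}
By cutting, $Z_n(\theta)$ is submultiplicative in $n$, so that
\begin{equation}
\Lambda(\theta)=\lim_{n\to\infty}\frac1n\log Z_n(\theta)
=\inf_{n\ge1}\frac1n\log Z_n(\theta)
\end{equation}
exists. It is even and convex, $\Lambda(0)=0$ by the definition of $\pc$, and
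$0\le\Lambda(\theta)\le L|\theta|$. In particular, $a_n\ge1$. For $k\ge0$, let
\begin{equation}\label{e:bk}
J_k=\{2^k,\dots,2^{k+1}-1\},\qquad\bar G_k=\sum_{n\in J_k}G_n,\qquad
b_k=\|\bar G_k\|_2^2,
\end{equation}
so that $\sum_kb_k\le\sB$.

For a bounded function $\kappa\ge0$ on $\Zd$, which we regard as a killing rate,
and for $\Omega\subset\Zd$, define
\begin{equation}
w^\kappa(\omega)=W(\omega)\prod_{i=0}^{|\omega|}\frac1{1+\kappa(\omega(i))},
\qquad\qquad
R^\kappa_\Omega(x,y)=\sum_{\omega:x\to y,\ \omega\subset\Omega}w^\kappa(\omega).
\end{equation}
We omit $\Omega$ when $\Omega=\Zd$. We multiply these symmetric kernels as
matrices, and a function placed between two kernels acts by multiplication. For
a constant $\lambda>0$, the measure $w^\lambda$ is proportional to $\mP_p$ with
$p=\pc/(1+\lambda)$.

In the remainder of this section, and in Section~\ref{s:half}, we assume that
$\sB<\infty$.

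\subsection{Cutting and gluing}
The following lemma is a version of the classical differential inequalities for
the susceptibility \cite{bff84,ms93}, extended to domains and to variable
killing rates.

\begin{lemma}\label{lem:glue}
Let $\kappa\ge\kappa'\ge0$. Then
\begin{equation}\label{e:cut}
R^{\kappa'}_\Omega\le R^\kappa_\Omega
+R^\kappa_\Omega(\kappa-\kappa')R^{\kappa'}_\Omega.
\end{equation}
If $\psi\ge0$ and $\tau_{\pc}^2*\psi\le\sB\,(\kappa-\kappa')$, then
\begin{equation}\label{e:glue}
R^\kappa_\Omega\,\psi\,R^{\kappa'}_\Omega\le\sB R^{\kappa'}_\Omega,\qquad\qquad
R^{\kappa'}_\Omega\,\psi\,R^\kappa_\Omega\le\sB R^{\kappa'}_\Omega.
\end{equation}
In particular, \eqref{e:glue} holds for a constant $\psi\le\kappa-\kappa'$.
\end{lemma}

\begin{proof}
For an $n$-step walk, telescoping the product gives
\begin{equation}\label{e:telescope}
w^{\kappa'}(\omega)-w^\kappa(\omega)=\sum_{t=0}^nw^\kappa(\omega[0,t])\,
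(\kappa-\kappa')(\omega(t))\,w^{\kappa'}(\omega[t,n]),
\end{equation}
and \eqref{e:cut} follows by cutting. For \eqref{e:glue}, take walks
$\alpha:x\to u$ and $\beta:u\to y$ in $\Omega$, and let $v$ be the first site of
$\alpha$ that lies on $\beta$. Following $\alpha$ up to $v$, and then $\beta$,
gives a walk $\omega:x\to y$ in $\Omega$ with a marked time $t$. The two
discarded pieces are walks between $v$ and $u$. Their total weight, including
the factor $\psi(u)$ and the sum over $u$, is at most $(\tau_{\pc}^2*\psi)(v)$.
Hence $(R^\kappa_\Omega\psi R^{\kappa'}_\Omega)(x,y)$ is at most $\sB$ times the
sum of \eqref{e:telescope} over $\omega$. This proves the first bound, and the
second is its transpose.
\end{proof}

Let $\lambda_\theta=e^{\Lambda(\theta)}-1$ and
$\hat R^\lambda(\theta)=\sum_xR^\lambda(o,x)e^{\theta x_1}
=\sum_n(1+\lambda)^{-n-1}Z_n(\theta)$, which is finite for
$\lambda>\lambda_\theta$. For $\lambda>\lambda'>\lambda_\theta$, \eqref{e:glue}
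gives $(\lambda-\lambda')\hat R^\lambda\hat R^{\lambda'}\le\sB\hat R^{\lambda'}$.
Letting $\lambda'\downarrow\lambda_\theta$, and recalling that $a_n\ge1$, we obtain
\begin{equation}\label{e:pole}
\hat R^\lambda(\theta)\le\frac{\sB}{\lambda-\lambda_\theta},\qquad\qquad
1\le\lambda R^\lambda1\le\sB.
\end{equation}
The first bound says that
$\sum_nZ_n(\theta)e^{-n\Lambda(\theta)}s^n\le\sB/(1-s)$ for $0<s<1$. By
Lemma~\ref{lem:taub}, with $A=(2e\sB)^2$,
\begin{equation}\label{e:Zn}
e^{n\Lambda(\theta)}\le Z_n(\theta)\le Ae^{n\Lambda(\theta)},\qquad\qquad
1\le a_n\le A,
\end{equation}
for all $n$ and $\theta$.

\subsection{Regularity of the length scale}
We measure upward displacement by
\begin{equation}
\sP_\lambda(h)=\lambda\sum_{x:x_1\ge h}R^\lambda(o,x).
\end{equation}
The goal of this section is the following proposition.

\begin{prop}\label{prop:scale}
The function $\Lambda$ is an increasing bijection of $[0,\infty)$. For $t\ge1$,
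define $\ell(t)$ by $\Lambda(1/\ell(t))=1/t$. There are $q<\infty$ and $\pi_1>0$
such that, for $1\le s\le t$,
\begin{gather}
c\,(t/s)^{1/q}\le\ell(t)/\ell(s)\le t/s,\label{e:doubling}\\
\sP_{1/t}(\ell(t))\ge\pi_1,\label{e:move}\\
\frac1t\sum_\omega w^{1/t}(\omega)\max_i|\omega_1(i)|\le C\ell(t).\label{e:range}
\end{gather}
\end{prop}

The proof uses two lemmas, which we prove at the end of the section. The first
shows that if a move of size $2h$ has some fixed probability, then the walk soon
leaves a slab of width $2h$. Let
\begin{equation}
\vep(h)=\sum_y\tau_{\pc}(y)^2\,\big(1\wedge|y_1|/h\big),
\end{equation}
which decreases to 0 as $h\to\infty$.

\begin{lemma}\label{lem:escape}
Let $h,\pi>0$ and $0<\sigma\le\lambda$. Suppose that $\sP_{4\lambda}(2h)\ge\pi$
and $\lambda\vep(h)\le\sigma$. Let $\phi(x)=1\wedge(|x_1|/h-1)_+$ and
$\kappa=2\sigma+\lambda\phi$. Then
\begin{equation}\label{e:escape}
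R^\kappa1\le\frac{4\sB^2}{\pi\lambda}.
\end{equation}
If also $\sigma\le\pi\lambda/(16\sB^2)$, then
$\sP_\sigma(h)\ge\pi_0\equiv1/(8\sB)$.
\end{lemma}

The point of the last statement is that $\pi_0$ does not depend on $\pi$. This
allows us to iterate, and leads to the second lemma, in which the exponent $q_0$
does not depend on $\pi$ either.

\begin{lemma}\label{lem:growth}
There is a $q_0\ge1$ with the following property. For each $\pi\in(0,1]$ there
are $c_\pi>0$ and $h_\pi<\infty$ such that, if $\lambda\le1$, $h\ge h_\pi$ and
$\sP_\lambda(h)\ge\pi$, then
\begin{equation}
\Lambda(\theta)\ge c_\pi\lambda\,(\theta h)^{q_0}\qquad(0<\theta\le1/h).
\end{equation}
\end{lemma}

\begin{proof}[Proof of Proposition~\ref{prop:scale}]
For fixed $h$, the sum of $\lambda R^\lambda(o,x)$ over $\|x\|_\infty<h$ tends to
0 as $\lambda\downarrow0$, since $\tau_{\pc}$ is finite. By \eqref{e:pole} and
symmetry, $\sP_\lambda(h)\ge1/(4d)$ for small $\lambda$. Lemma~\ref{lem:growth}
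therefore gives
\begin{equation}\label{e:poly}
\Lambda(\theta)\ge c\,\theta^{q_0}\qquad\text{for small }\theta>0.
\end{equation}
With convexity, this proves the first assertion and the upper bound in
\eqref{e:doubling}.

Next we record a second moment bound. Let $K_1=\log(2eA)$ and $\theta>0$. If
$n\Lambda(\theta)\ge K_1$, then by \eqref{e:Zn} the sites with $x_1\ge1/\theta$
contribute at least $2eA-eA\ge1$ to $Z_n(\theta)$. By the Cauchy--Schwarz
inequality,
\begin{equation}\label{e:PZ}
\sum_{x:x_1\ge1/\theta}G_n(x)\ge\frac1{Z_n(2\theta)}
\ge A^{-1}e^{-n\Lambda(2\theta)}\qquad\text{if }n\Lambda(\theta)\ge K_1.
\end{equation}
Suppose that $\Lambda(\theta)\le1$ and $\Lambda(2\theta)\le K\Lambda(\theta)$.
Summing \eqref{e:PZ} over the $n$ with $K_1\le n\Lambda(\theta)\le K_1+2$, of
which there are at least $1/\Lambda(\theta)$, we get
\begin{equation}\label{e:PZ2}
\sP_{\Lambda(\theta)}(1/\theta)\ge\pi(K)\equiv A^{-1}e^{-(K_1+2)K-K_1-3}.
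\end{equation}

Let $q=q_0+1$. We claim that
\begin{equation}\label{e:Ldoubling}
\Lambda(\theta')\le C\,(\theta'/\theta)^q\Lambda(\theta)\qquad(0<\theta\le\theta').
\end{equation}
If $\theta$ is bounded away from 0, this follows from convexity and
$\Lambda(\theta')\le L\theta'$. For small $\theta$, let $\theta^*$ maximize
$\Lambda(u)/u^q$ over $u\ge\theta$. The maximum is at least $c/\theta$ by
\eqref{e:poly}, and at most $L(\theta^*)^{1-q}$. Hence $\theta^*\to0$ as
$\theta\to0$. By maximality, $\Lambda(2\theta^*)\le2^q\Lambda(\theta^*)$, so that
\eqref{e:PZ2} applies at $\theta^*$ with $K=2^q$. For small $\theta$ we can then
use Lemma~\ref{lem:growth} with $\lambda=\Lambda(\theta^*)$ and $h=1/\theta^*$,
and obtain $\Lambda(\theta)\ge c\,\Lambda(\theta^*)(\theta/\theta^*)^{q_0}$. By
maximality again,
\[
\Lambda(\theta')\le\Lambda(\theta^*)(\theta'/\theta^*)^q
\le C\Lambda(\theta)(\theta^*/\theta)^{q_0}(\theta'/\theta^*)^q
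\le C\Lambda(\theta)(\theta'/\theta)^q.
\]
This proves \eqref{e:Ldoubling}, and thus the lower bound in \eqref{e:doubling}.
Now \eqref{e:move} follows from \eqref{e:PZ2} with $K=2^qC$.

It remains to prove \eqref{e:range}. Let $\Delta_{k,j}$ be the change in height
over a dyadic interval $[j2^k,(j+1)2^k]\subset[0,n]$. By cutting and
\eqref{e:Zn}, $\mE_n\exp(|\Delta_{k,j}|/\ell(2^k))\le2eA^3$. By Jensen's
inequality, $\mE_n\max_j|\Delta_{k,j}|\le\ell(2^k)\log(2eA^3n2^{-k})$. Each
$\omega_1(i)$ is a sum of at most one such increment for each $k$. Therefore, by
\eqref{e:doubling},
\[
\mE_n\max_i|\omega_1(i)|\le\sum_{k:2^k\le n}\ell(2^k)\log(2eA^3n2^{-k})
\le C\ell(n)\le C\,(1+n/t)\,\ell(t).
\]
Multiplying by $t^{-1}(1+1/t)^{-n-1}a_n$ and summing over $n$ gives
\eqref{e:range}.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:escape}]
Since $\phi(v+y)\le\phi(v)+(1\wedge|y_1|/h)$, we have
\[
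\tau_{\pc}^2*(\lambda\phi)\le\sB\lambda\phi+\lambda\vep(h)\le\sB\,(\kappa-\sigma).
\]
Hence \eqref{e:glue} gives
\begin{equation}\label{e:esc1}
R^\kappa(\lambda\phi)R^\sigma\le\sB R^\sigma.
\end{equation}
As $R^\sigma1$ is a positive constant, the function $R^\kappa(\lambda\phi)$ is
bounded by $\sB$. From any site, a move of size at least $2h$ away from height 0
ends where $\phi=1$. Thus $\lambda R^{4\lambda}\phi\ge\pi/4$ everywhere. Also
$4\lambda-\kappa\ge\lambda$, so that
$\lambda R^\kappa R^{4\lambda}\le\sB R^\kappa$ by \eqref{e:glue}. Applying both
sides to the function $\lambda\phi$, we find
$\frac14\pi\lambda R^\kappa1\le\sB^2$, which is \eqref{e:escape}.

Now let $\sigma\le\pi\lambda/(16\sB^2)$, so that $\sigma R^\kappa1\le\frac14$. By
\eqref{e:cut}, $R^\sigma\le R^\kappa+R^\kappa(\sigma+\lambda\phi)R^\sigma$. We
apply this to the constant function and divide by $R^\sigma1\ge1/\sigma$. The
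result is $1\le2\sigma R^\kappa1+R^\kappa(\lambda\phi)$, and hence
$R^\kappa(\lambda\phi)\ge\frac12$. Let $f(x)={\bf 1}\{|x_1|\ge h\}$. By symmetry,
$\sigma R^\sigma f\ge\frac12$ on the support of $\phi$. Therefore
\eqref{e:esc1} yields $2\sB\,\sP_\sigma(h)=\sB\,\sigma(R^\sigma f)(o)\ge\frac14$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:growth}]
By \eqref{e:glue}, $\frac\lambda2R^\lambda R^{\lambda/2}\le\sB R^{\lambda/2}$, so
that
\[
\sP_{\lambda/2}(h+h')\ge\frac1{2\sB}\,\sP_\lambda(h)\,\sP_{\lambda/2}(h').
\]
Also $\sP_{\lambda/2}\ge\frac12\sP_\lambda$. Hence $\sP_\lambda(h)\ge\pi$ implies
$\sP_{\lambda/2}(4h)\ge\pi'\equiv(\pi/2\sB)^4$. Let $M_\pi=128\sB^2/\pi'$. We
apply Lemma~\ref{lem:escape} with $(\lambda/8,2h,\pi')$ in place of
$(\lambda,h,\pi)$, and with $\sigma=\lambda/M_\pi$. Its condition on $\vep$ holds
when $h$ is large enough, depending only on $\pi$. We obtain
$\sP_{\lambda/M_\pi}(2h)\ge\pi_0$. Let $M=M_{\pi_0}$. By iteration, for $h\ge h_\pi$,
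\[
\sP_{\lambda_k}(2^kh)\ge\pi_0,\qquad\lambda_k=\lambda M_\pi^{-1}M^{1-k}
\qquad(k\ge1).
\]
Let $K_0=\log(3\sB/\pi_0)\ge1$, and take the least $k\ge1$ with
$2^kh\theta\ge K_0$. Then $2^k\le2K_0/(\theta h)$, and
$\lambda_k\hat R^{\lambda_k}(\theta)\ge e^{K_0}\pi_0=3\sB$. By \eqref{e:pole},
this forces $\lambda_\theta>\lambda_k/2$. Hence $\Lambda(\theta)\ge\lambda_k/3$,
and the lemma follows with $q_0=\log_2M$.
\end{proof}

\section{Diffusive behavior under the bubble condition}\label{s:half}
In this section we prove Theorem~\ref{thm:diffusive}, and deduce that
$\sB=\infty$ when $d\le4$. Fix $\mu\in(0,\frac12]$. All constants below are
independent of $\mu$. With $p=\pc/(1+\mu)$, let
\begin{equation}
\sX=(R^\mu1)(o)=\frac{\chi_p}{1+\mu},\qquad\qquad
\sH=(R^\mu_\mH1)(o)=\frac{\chi_p^+}{1+\mu}.
\end{equation}
By \eqref{e:pole}, $\sX\asymp1/\mu$. A \emph{free walk} is a random walk with law
$w^\mu/\sX$, and a \emph{half-space walk} is a random walk in $\mH$ with law
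$w^\mu/\sH$. Both are self-avoiding.

The key estimate is the following, whose proof is deferred to
Section~\ref{ss:conditioned}. Recall \eqref{e:bk}.

\begin{prop}\label{prop:key}
Let $\alpha$ be a free walk or a half-space walk. Then, for $k\ge0$,
\begin{equation}\label{e:key}
\sup_y\sum_{n\in J_{k+3}}\mP(\alpha(n)=y)\le C2^{-k}b_k.
\end{equation}
\end{prop}

\subsection{Asymptotics of $\chi_p^+$ and $\ell(t)$}\label{ss:asymp}
We show that
\begin{equation}\label{e:goal}
\sH^2\asymp\sX,\qquad\qquad\sH\asymp\ell(1/\mu).
\end{equation}

Let $\alpha$ and $\beta$ be independent, each a free or a half-space walk,
translated so that their starting points are at $\ell^\infty$-distance $N\ge16L$.
If $\alpha(n)=\beta(n')$, then $n\vee n'\ge N/(2L)$. We sum over the $k$ with
$n\vee n'\in J_{k+3}$, and condition on the walk with the smaller time. It visits
at most $2^{k+4}$ sites by that time. Hence \eqref{e:key} gives
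\begin{equation}\label{e:disjoint}
\mP(\alpha\cap\beta\ne\varnothing)\le C\sum_{k:\,2^{k+5}L>N}b_k.
\end{equation}
Since $\sum_kb_k\le\sB$, we can fix $N$, independently of $\mu$, so that the
right-hand side is at most $\frac12$.

\begin{proof}[Proof of $\sH^2\asymp\sX$]
Cutting at the first lowest site gives $\sX\le(1+\mu)\sH^2$. For the converse,
take disjoint walks $\alpha$ from $o$ and $\beta$ from $Ne_2$, both in $\mH$.
Traverse $\alpha$ backwards, step down to $-e_1$, go straight to $-e_1+Ne_2$,
step up to $Ne_2$, and follow $\beta$. The result is self-avoiding. Its lowest
sites are exactly those of the straight segment, so that it determines
$(\alpha,\beta)$ even after translation. The $N+2$ added steps cost a constant
factor. By \eqref{e:disjoint}, $\sX\ge c\,\sH^2$.
\end{proof}

\begin{proof}[Proof of $\sH\asymp\ell(1/\mu)$]
Let $\cN(\omega)$ be the number of \emph{record times}, which are the $t\ge1$
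with $\omega_1(t)<\min_{s<t}\omega_1(s)$. Then
$\cN\le-\min_i\omega_1(i)\le L\cN$. By \eqref{e:move}, \eqref{e:range} and
symmetry,
\begin{equation}\label{e:records}
\sum_\omega w^\mu(\omega)\,\cN(\omega)\asymp\sX\,\ell(1/\mu).
\end{equation}
The part of a walk before a record time, reversed and translated, is a walk in
$\mH$. By cutting, the left-hand side of \eqref{e:records} is at most
$(1+\mu)\sH\sX$. This proves that $\ell(1/\mu)\le C\sH$.

For the converse, take a walk $\alpha$ in $\mH$ from $o$, and a disjoint
unconstrained walk $\beta$ from $-Ne_1$. Let $j\in\{1,\dots,N\}$ be minimal with
$-je_1\in\beta$. Traverse $\alpha$ backwards, go straight down to $-je_1$, and
follow $\beta$ from there. The result is self-avoiding, and it visits $-e_1$ at a
record time. Together with this time and $j$, it determines $\alpha$ and the
retained part of $\beta$. The discarded part has total weight at most
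$\tau_{\pc}((N-j)e_1)\le\sB^{1/2}$. By \eqref{e:disjoint}, $\frac12\sH\sX$ is
therefore at most $C$ times the left-hand side of \eqref{e:records}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:diffusive}]
By \eqref{e:goal}, $\chi_p^+\asymp(\pc-p)^{-1/2}$ and $\ell(t)\asymp t^{1/2}$.
Equivalently, $\Lambda(\theta)\asymp\theta^2$ for $\theta$ in any bounded set.
Since $\Lambda(m_p)=\log(\pc/p)$, this proves \eqref{e:mass}. By \eqref{e:Zn},
\[
\mP_n(|\omega_1(n)|\ge r)\le2Ae^{Cn\theta^2-\theta r}\qquad(0\le\theta\le1),
\]
where we may assume that $C\ge L$. The probability vanishes for $r>Ln$, and for
$r\le Ln$ we take $\theta=r/(2Cn)$. This proves the tail bound in \eqref{e:msd},
and hence the upper bound on $\mE_n|\omega(n)|^2$. For $n\ge K_1$, \eqref{e:PZ}
with $\theta=1/\ell(n/K_1)$ shows that $\mP_n(\omega_1(n)\ge cn^{1/2})\ge c$,
which gives the lower bound. For $1\le n<K_1$ we use $|\omega(n)|\ge1$.
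\end{proof}

\begin{proof}[Proof that $\sB=\infty$ for $d\le4$]
Suppose that $\sB<\infty$. By \eqref{e:msd} and $a_n\ge1$, the function
$\bar G_k$ has mass at least $2^{k-1}$ in a ball of radius $C2^{k/2}$. By the
Cauchy--Schwarz inequality, $b_k\ge c\,2^{k(2-d/2)}$. Since
$\sum_kb_k\le\sB$, we must have $d>4$.
\end{proof}

\subsection{Bounds on the half-space walk}\label{ss:conditioned}
We are left to prove Proposition~\ref{prop:key}. Let $F_n(x)$ be the weight of
the $n$-step walks in $\mH$ from $o$ to $x$, and let $f_n=\sum_xF_n(x)$. For real
$h\ge0$, let
\begin{equation}
V(h)=\mu\,(R^\mu_\mH1)(\lfloor h\rfloor e_1).
\end{equation}
This function is nondecreasing and at most $\sB$. We also regard it as a function
on $\mH$, through the height. By cutting, a half-space walk satisfies
\begin{equation}\label{e:htransform}
\mP(\alpha(n)=y)\le F_n(y)\,\frac{V(y_1)}{V(0)}.
\end{equation}
Let $T=1/(2\mu)\ge1$. For $1\le t\le T$, \eqref{e:glue} with $\kappa=1/t$,
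$\kappa'=\mu$ and $\psi=1/(2t)$ shows that $V$ is superharmonic up to a constant:
\begin{equation}\label{e:super}
\frac1t\,R^{1/t}_\mH V\le2\sB\,V.
\end{equation}

\begin{lemma}\label{lem:V}
There is a $q'<\infty$ such that, for $0\le h\le h'$, $t\ge1$ and $n\ge1$,
\begin{gather}
V(h')\le C\Big(\frac{1+h'}{1+h}\Big)^{q'}V(h),\label{e:V1}\\
\sum_{j\le t}\sum_xF_j(x)V(x_1)\le Ct\,V(0),\label{e:V2}\\
f_n\,V(\ell(n))\le C\,V(0).\label{e:V3}
\end{gather}
\end{lemma}

\begin{proof}[Proof of Proposition~\ref{prop:key} assuming Lemma~\ref{lem:V}]
Let $m=2^k$. We cut two consecutive pieces, with lengths in $J_k$, from a walk
with length in $J_{k+3}$, and average over the $m^2$ choices of lengths. This
gives
\begin{equation}\label{e:conv}
\bar G_{k+3}\le m^{-2}\,\bar G_k*\bar G_k*\sum_{n<16m}G_n.
\end{equation}
Since $\|\bar G_k*\bar G_k\|_\infty\le b_k$ and $a_n\le A$, we obtain
\begin{equation}\label{e:sup}
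\|\bar G_{k+3}\|_\infty\le16A\,2^{-k}b_k.
\end{equation}
A free walk has $\mP(\alpha(n)=y)\le G_n(y)$ by cutting, so that \eqref{e:sup}
proves \eqref{e:key} in this case.

For a half-space walk, we cut off three final pieces in the same way:
\[
\sum_{n\in J_{k+3}}F_n\le m^{-3}\,\bar F*\bar G_k*\bar G_k*\bar G_k,\qquad
\text{where }\bar F=\sum_{m\le j<16m}F_j.
\]
Let $y=u+x^{1}+x^{2}+x^{3}$ be the corresponding decomposition of the endpoint.
By \eqref{e:V1},
\[
V(y_1)\le C\,\big[V(u_1)+V(\ell(m))\big]
\sum_{i=1}^3\Big(1+\frac{|x^{i}_1|}{\ell(m)}\Big)^{q'}.
\]
In the $i$th term, we sum over the two pieces other than the $i$th, using
$\|\bar G_k*\bar G_k\|_\infty\le b_k$. The sum over $x^i$ is at most $Cm$,
because \eqref{e:Zn} gives $\sum_xG_n(x)e^{|x_1|/\ell(m)}\le2Ae^2$ for
$n\in J_k$. The sum over $u$ is at most $CmV(0)$, by
\eqref{e:V2}--\eqref{e:V3}. With \eqref{e:htransform}, we arrive at the bound
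$Cm^{-3}\cdot b_k\cdot m\cdot m$, as required.
\end{proof}

\begin{proof}[Proof of \eqref{e:V1}]
It suffices to show that $V(2h+1)\le CV(h)$ for integers $h\ge0$. By
\eqref{e:range} and Markov's inequality, there is an integer $K$ such that, for
every $t\ge1$, the walks with $\max_i|\omega_1(i)|>K\ell(t)$ have
$t^{-1}w^{1/t}$-measure at most $\frac12(\pi_1\wedge1)$. There are three cases.

If $h\ge2K\ell(T)$, then $h\ge K\ell(1/\mu)$ by \eqref{e:doubling}. Hence
$V(h)\ge\frac12$, while $V(2h+1)\le\sB$.

If $K\ell(1)\le h\le2K\ell(T)$, choose $t\in[1,T]$ with
$K\ell(t)\le h\le2K\ell(t)$. Start at any integer height $j\ge h$. By
\eqref{e:move}, the walks that stay in $\mH$ and gain height at least $\ell(t)$
have $t^{-1}w^{1/t}$-measure at least $\pi_1/2$. Thus \eqref{e:super} gives
$\frac12\pi_1V(j+\lceil\ell(t)\rceil)\le2\sB V(j)$. After $4K$ iterations from
$j=h$ we reach a height of at least $3h\ge2h+1$.

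If $h<K\ell(1)$, we use \eqref{e:super} with $t=1$ and keep only the single step
$e_1$. This gives $V(j+1)\le CV(j)$, which we iterate a bounded number of times.
\end{proof}

\begin{proof}[Proof of \eqref{e:V2}]
For $t\le T$, this is \eqref{e:super} at $o$, since $(1+1/t)^{-j-1}\ge e^{-2}$
for $j\le t$. For $n>T$, cutting gives $f_n\le A\min_{j\le T}f_j$, and the
definition of $V(0)$ gives $\min_{j\le T}f_j\le CV(0)$. As $V\le\sB$, each term
with $j>T$ in \eqref{e:V2} is at most $CV(0)$.
\end{proof}

\begin{proof}[Proof of \eqref{e:V3}]
We show that the surviving walks do not concentrate near the boundary. The
recursion that we use is modeled on separation lemmas for random walks; see
\cite{l96}. Let $\delta\in(0,\frac14]$ be a constant to be chosen, and let
\[
h=\tfrac12\ell(\delta n),\qquad\qquad n'=\lfloor n/2\rfloor.
\]
We take $n\ge n_0(\delta)$, so that $\delta n\ge1$ and $\vep(h)\le4\delta$. In
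this proof, $C$ and $C_1$ do not depend on $\delta$.

First consider the $n$-step walks in $\mH$ that have more than $\delta n$ sites
above height $h$. By cutting at such a site and using \eqref{e:V2}, their weight
is at most
\begin{equation}\label{e:high}
\frac A{\delta n}\sum_{j\le n}\sum_{x:x_1>h}F_j(x)\le\frac{C\,V(0)}{\delta\,V(h)}.
\end{equation}

For the other walks, let $Q_j(x)$ be the weight of the $j$-step walks from $x$
that have at most $\delta n$ sites outside the slab $\{|y_1|\le h\}$. We apply
Lemma~\ref{lem:escape} with $\lambda=1/(4\delta n)$, $\sigma=1/n$ and $\pi=\pi_1$,
which is allowed by \eqref{e:move}. A walk counted in $Q_j(x)$ with $j\le n$ has
$w^\kappa\ge e^{-5}W$. Hence \eqref{e:escape} gives
$\sum_{j\le n}Q_j(x)\le C\delta n$. By cutting, $Q_{n-n'}(x)\le AQ_j(x)$ for every
$j\le n-n'$, and therefore $Q_{n-n'}(x)\le C\delta$. Cutting at time $n'$, and
adding \eqref{e:high}, we obtain
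\[
f_n\le C\delta\,f_{n'}+\frac{C\,V(0)}{\delta\,V(h)}.
\]

Let $r_n=f_nV(\ell(n))/V(0)$. By \eqref{e:doubling}, $\ell(n)\le3\ell(n')$ and
$\ell(n)\le2h/\delta$. It follows from \eqref{e:V1} that
\[
r_n\le C_1\delta\,r_{n'}+C\delta^{-q'-1}\qquad(n\ge n_0(\delta)).
\]
We now fix $\delta$ with $C_1\delta\le\frac12$. For $n<n_0(\delta)$, $r_n$ is
bounded by \eqref{e:V1} and $f_n\le A$. By induction, $r_n$ is bounded for all
$n$, uniformly in $\mu$.
\end{proof}

This completes the proof of Lemma~\ref{lem:V}, and hence of
Theorem~\ref{thm:diffusive}.

\section{Intersections of two independent walks}\label{s:meet}
In this section we prove Theorem~\ref{thm:tight}, and we no longer assume that
$\sB<\infty$. The theorem implies \eqref{e:meet}. Indeed, for $d\le4$ it shows
that $\lim_r\rho(r)>0$, while for any $p_0<\pc$ the lengths, and hence $\cT$, are
tight over $p\le p_0$.

For $\mu>0$, we write $\mP^\mu=\mP_p$ with $p=\pc/(1+\mu)$, so that
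$\mP^\mu=w^\mu/\sX$ with $\sX=R^\mu1\ge1/\mu$. By cutting,
\begin{equation}\label{e:prefix}
\mP^\mu(\beta[0,j]=\gamma)\le W(\gamma)\qquad\text{for every $j$-step walk }\gamma.
\end{equation}
Therefore $\rho(r)\le\sum_{i+j>r}\sum_xG_i(x)G_j(x)$. This tends to 0 if
$\sB<\infty$, which proves one direction of the theorem. From now on we assume
that $\rho(r)\to0$, and prove that $\sB<\infty$.

We first bound $a_n$. Choose $r_0$ with $\rho(r_0)\le\frac12$. Given two walks
with $\cT\le r_0$, take the meeting $\omega(i)=\omega'(j)$ with the largest $i$,
and discard $\omega[0,i]$ and $\omega'[0,j]$. What remains is one walk with a
marked site. Since $i,j\le r_0$, this gives
$\frac12\chi_p^2\le C\partial_p(p\chi_p)$. Integrating the resulting bound
$-\partial_p(p\chi_p)^{-1}\ge cp^{-2}$ up to $\pc$, we obtain
$\chi_p\le C/(1-p/\pc)$. By Lemma~\ref{lem:taub}, there is a constant $A$ such that
\begin{equation}\label{e:an}
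a_n\le A,\qquad\qquad\sX\le A/\mu.
\end{equation}
In particular, \eqref{e:conv} and \eqref{e:sup} remain valid.

For a fixed walk $\gamma$, and $\beta$ with law $\mP^\mu$, let
\[
u(\gamma)=\mP^\mu(\cT(\gamma,\beta)=0),\qquad\qquad
h_r^\mu(\gamma)=\mP^\mu(\cT(\gamma,\beta)>r).
\]
For pairs $(k,\mu)$ with $2^k\mu\le1$, let
\begin{equation}
\zeta_r(k,\mu)=2^{-k}\sum_{\gamma:|\gamma|<2^{k+1}}W(\gamma)\,h_r^\mu(\gamma).
\end{equation}
Each $\gamma$ in this sum has $W(\gamma)\le e^2w^\mu(\gamma)$. Hence, by
\eqref{e:an},
\begin{equation}\label{e:zeta}
\zeta_r(k,\mu)\le\frac{C\rho(r)}{2^k\mu}.
\end{equation}
The following lemma converts bounds on intersection probabilities into bounds on
the bubble.

\begin{lemma}\label{lem:Q}
Let $\cQ$ be a set of such pairs on which $\zeta_r\to0$ uniformly as
$r\to\infty$. Then there is a constant $C$ such that, for every $\mu$,
\begin{equation}\label{e:Q}
\sum_{k:(k,\mu)\in\cQ}\Big(b_{k+3}^{1/2}-\tfrac12b_k^{1/2}\Big)_+^2\le C.
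\end{equation}
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:tight} assuming Lemma~\ref{lem:Q}]
We use the lemma twice. By \eqref{e:zeta}, it applies to
$\cQ=\{(k,2^{-k}):k\ge0\}$. This gives $b_{k+3}^{1/2}\le C+\frac12b_k^{1/2}$, so
that $b^*=\sup_kb_k$ is finite.

We next show that the lemma applies to the set of all pairs. Let $M\ge8$ be a
power of 2, and let $t=M2^k$. If $\mu\ge1/t$, then $\zeta_r(k,\mu)\le CM\rho(r)$
by \eqref{e:zeta}. Suppose that $\mu<1/t$. Let $E$ be the event that
$\gamma(i)=\beta(j)$ for some $i,j$ with $i+j>r$ and $j\le t$. If $|\beta|\le2t$,
then $\mP^\mu(\beta)\le W(\beta)/t$. If $|\beta|>2t$ and $E$ occurs, then it
occurs for $\beta[0,s]$ for each $s\in(t,2t]$, and we average \eqref{e:prefix}
over $s$. Together,
\[
\mP^\mu(E)\le\frac2t\sum_{\beta\in E,\ |\beta|\le2t}W(\beta)\le C\,h_r^{1/t}(\gamma).
\]
By \eqref{e:prefix} and \eqref{e:sup}, $\beta$ visits a given site after time $t$
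with probability at most $Cb^*/t$. As $\gamma$ has at most $2^{k+1}$ sites, we
conclude from \eqref{e:zeta} that
\[
\zeta_r(k,\mu)\le CM\rho(r)+Cb^*/M
\]
for all pairs. Taking first $M$ and then $r$ large, we see that $\zeta_r\to0$
uniformly.

We let $\mu\downarrow0$ in \eqref{e:Q}, which then holds with the sum over all
$k$. The triangle inequality in $\ell^2$, applied to finite sums, shows that
$\sum_kb_k<\infty$. Finally, we split $\sB=\sum_{n,n'}\sum_xG_n(x)G_{n'}(x)$
according to the larger of $n$ and $n'$. By \eqref{e:sup} and \eqref{e:an},
\[
\sB\le C+2\sum_k\|\bar G_{k+3}\|_\infty\sum_{n<2^{k+4}}a_n\le C+C\sum_kb_k<\infty.
\qedhere
\]
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:Q}]
Let $\epsilon=1/(32A)$. Choose $r$ with $2\zeta_r\le\epsilon/2$ on $\cQ$, and put
$\delta=1/(2A(r+1)^2)$. Then choose $r'$ such that
\begin{equation}\label{e:r'}
\rho(r')\le\delta^2/4,\qquad\qquad
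4A(r+1)\delta^{-2}\zeta_{r'}\le\epsilon/2\quad\text{on }\cQ.
\end{equation}
Fix $\mu$. We call $\gamma$ \emph{good} if $u(\gamma)\ge\delta$ and
$h^\mu_{r'}(\gamma)\le\delta^2/4$. Let $\Gamma(x)$ be the weight of the good walks
from $o$ to $x$ of length at most $2/\mu$.

We first show, by a last-intersection argument as in \cite{l91}, that
\begin{equation}\label{e:Gamma}
\|\Gamma\|_2^2\le2e^4(r'+1)\delta^{-2}.
\end{equation}
Take two such good walks $\gamma,\gamma'$ with the same endpoint, and independent
$\beta,\beta'$ with law $\mP^\mu$. With probability at least
$\delta^2-\delta^2/4-\delta^2/4$, we have
\[
\cT(\gamma,\beta)=\cT(\gamma',\beta')=0,\qquad
\cT(\gamma',\beta)\le r',\qquad\cT(\beta,\beta')\le r'.
\]
Let $\omega$ be the reversal of $\gamma$ followed by $\beta$, and define $\omega'$
likewise. These two walks are self-avoiding and have a common starting point,
which we translate to $o$. They determine $\gamma,\gamma',\beta,\beta'$ once
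$|\gamma|$ is known. Moreover, the last time at which $\omega$ visits $\omega'$
lies between $|\gamma|$ and $|\gamma|+r'$. Hence each pair $(\omega,\omega')$
arises at most $r'+1$ times. Since $W(\gamma)w^\mu(\beta)\le e^2w^\mu(\omega)$, we
obtain $\frac12\delta^2\|\Gamma\|_2^2\,\sX^2\le e^4(r'+1)\sX^2$, which is
\eqref{e:Gamma}.

Next we show that most walks become good after a few steps are removed. Let
$\gamma^{(i)}$ be $\gamma$ with its first $i$ steps removed, translated to start
at $o$. We call $\gamma$ \emph{fine} if $\gamma^{(i)}$ is good for some $i\le r$.
Suppose that $h^\mu_r(\gamma)\le\frac12$. If $\cT(\gamma,\beta)\le r$, then the
meeting $\gamma(i)=\beta(j)$ with the largest $i$ satisfies $i,j\le r$ and
$\cT(\gamma^{(i)},\beta^{(j)})=0$. By cutting $\beta$ at time $j$,
\[
\tfrac12\le\sum_{i\le r\wedge|\gamma|}\ \sum_{j\le r}a_j\,u(\gamma^{(i)}),
\]
so that $u(\gamma^{(i)})\ge\delta$ for some $i\le r$. Thus a walk that is not
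fine has either $h_r^\mu(\gamma)>\frac12$, or
$h^\mu_{r'}(\gamma^{(i)})>\delta^2/4$ for some $i\le r$. Let $(k,\mu)\in\cQ$. By
Markov's inequality, cutting and \eqref{e:r'}, the walks with length in $J_k$ that
are not fine have weight at most $\epsilon2^k$.

Let $\bar G_k^{\rm f}$ be the contribution of the fine walks to $\bar G_k$. Let
$\Gamma_k$ be the part of $\Gamma$ due to lengths in $[2^k-r,2^{k+1})$. By cutting,
$\bar G_k^{\rm f}\le\sum_{i\le r}G_i*\Gamma_k$. Each length belongs to at most
$r+1$ of these intervals, so that \eqref{e:Gamma} gives
\begin{equation}\label{e:fine}
\sum_{k:(k,\mu)\in\cQ}\|\bar G_k^{\rm f}\|_2^2
\le A^2(r+1)^2\sum_k\|\Gamma_k\|_2^2\le A^2(r+1)^4\|\Gamma\|_2^2\le C.
\end{equation}
In \eqref{e:conv}, we split the first factor $\bar G_k$ into $\bar G_k^{\rm f}$
and the remainder. By Young's inequality,
\[
b_{k+3}^{1/2}\le16A\,2^{-k}\Big(A2^k\|\bar G_k^{\rm f}\|_2+\epsilon2^kb_k^{1/2}\Big)
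=16A^2\|\bar G_k^{\rm f}\|_2+\tfrac12b_k^{1/2}.
\]
Together with \eqref{e:fine}, this proves \eqref{e:Q}.
\end{proof}

The proofs of Theorems~\ref{thm:tight} and \ref{thm:main} are now complete.

\appendix
\section{Bounds on submultiplicative sequences}\label{s:taub}
The following lemma is a form of a Tauberian bound of Hutchcroft \cite{h19}. We
include the short proof.

\begin{lemma}\label{lem:taub}
Let $z_n\ge0$ satisfy $z_{n+m}\le z_nz_m$, and suppose that
$\sum_nz_ns^n\le K/(1-s)$ for $0<s<1$, where $K\ge1$. Then $z_n\le(2eK)^2$ for
all $n$.
\end{lemma}

\begin{proof}
Clearly $z_0\le K$. For $n\ge1$, take $s=n/(n+1)$, so that $s^n\ge1/e$ and
$\sum_{t\le n}z_t\le eK(n+1)$. Fewer than half of the $t\in\{0,\dots,n\}$ have
$z_t>2eK$. Hence there is a $t$ for which both $z_t$ and $z_{n-t}$ are at most
$2eK$, and $z_n\le z_tz_{n-t}$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{bbs15a}R. Bauerschmidt, D. C. Brydges and G. Slade.
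Logarithmic correction for the susceptibility of the 4-dimensional weakly
self-avoiding walk: a renormalisation group analysis.
{\it Commun. Math. Phys.} {\bf 337} (2015): 817--877.

\bibitem{bbs15b}R. Bauerschmidt, D. C. Brydges and G. Slade.
Critical two-point function of the 4-dimensional weakly self-avoiding walk.
{\it Commun. Math. Phys.} {\bf 338} (2015): 169--193.

\bibitem{bff84}A. Bovier, G. Felder and J. Fr\"ohlich.
On the critical properties of the Edwards and the self-avoiding walk model of
polymer chains. {\it Nucl. Phys. B} {\bf 230} (1984): 119--147.

\bibitem{bs85}D. C. Brydges and T. Spencer.
Self-avoiding walk in 5 or more dimensions.
{\it Commun. Math. Phys.} {\bf 97} (1985): 125--148.

\bibitem{dh13}H. Duminil-Copin and A. Hammond.
Self-avoiding walk is sub-ballistic.
{\it Commun. Math. Phys.} {\bf 324} (2013): 401--423.

\bibitem{dmps26}H. Duminil-Copin, A. Markar, R. Panis and G. Slade.
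A random walk approach to high-dimensional critical phenomena.
Preprint (2026), arXiv:2605.21438.

\bibitem{dp25}H. Duminil-Copin and R. Panis.
New lower bounds for the (near) critical Ising and $\varphi^4$ models' two-point
functions. {\it Commun. Math. Phys.} {\bf 406} (2025).

\bibitem{et60}P. Erd\H{o}s and S. J. Taylor.
Some intersection properties of random walk paths.
{\it Acta Math. Acad. Sci. Hungar.} {\bf 11} (1960): 231--248.

\bibitem{hw62}J. M. Hammersley and D. J. A. Welsh.
Further results on the rate of convergence to the connective constant of the
hypercubical lattice. {\it Quart. J. Math. Oxford} {\bf 13} (1962): 108--110.

\bibitem{hs92a}T. Hara and G. Slade.
Self-avoiding walk in five or more dimensions. I. The critical behaviour.
{\it Commun. Math. Phys.} {\bf 147} (1992): 101--136.

\bibitem{hs92b}T. Hara and G. Slade.
The lace expansion for self-avoiding walk in five or more dimensions.
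{\it Rev. Math. Phys.} {\bf 4} (1992): 235--327.

\bibitem{hsa05}R. van der Hofstad and A. Sakai.
Critical points for spread-out self-avoiding walk, percolation and the contact
process above the upper critical dimensions.
{\it Probab. Theory Relat. Fields} {\bf 132} (2005): 438--470.

\bibitem{h19}T. Hutchcroft.
Self-avoiding walk on nonunimodular transitive graphs.
{\it Ann. Probab.} {\bf 47} (2019): 2801--2829.

\bibitem{l91}G. F. Lawler.
{\it Intersections of Random Walks}. Birkh\"auser, Boston (1991).

\bibitem{l96}G. F. Lawler.
Cut times for simple random walk.
{\it Electron. J. Probab.} {\bf 1} (1996): no.~13.

\bibitem{ms93}N. Madras and G. Slade.
{\it The Self-Avoiding Walk}. Birkh\"auser, Boston (1993).

\bibitem{p96}Y. Peres.
Points of increase for random walks.
{\it Israel J. Math.} {\bf 95} (1996): 341--347.

\bibitem{sa54}E. Sparre Andersen.
On the fluctuations of sums of random variables II.
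{\it Math. Scand.} {\bf 2} (1954): 195--223.

\end{thebibliography}
\end{document}
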